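\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\fold}{fold}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ANdim}{\dim_{AN}}

\begin{document}

\title[The Assouad--Nagata dimension of $2$--complexes]{The Assouad--Nagata dimension of nonpositively curved $2$--complexes with rational angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a piecewise Euclidean $\CAT(0)$ $2$--complex with finitely many shapes of cells, all of whose angles are rational multiples of $\pi$. We show that $X$ has Assouad--Nagata dimension at most two. The bound is sharp, and $X$ need not be locally finite. The case of equilateral triangles answers a question of Blufstein, Chepoi, Gui and Osajda.

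As an application, we show that every two-dimensional Artin group has finite asymptotic dimension. More generally, finite asymptotic dimension passes from the vertex stabilizers to any finitely generated group acting cellularly, isometrically and cocompactly on such a complex.
\end{abstract}

\maketitle

\section{Introduction}

Asymptotic dimension, introduced by Gromov \cite{Gromov}, measures how efficiently a space can be covered by bounded sets at large scales. Its finiteness has strong consequences, such as Yu's theorem on the Novikov conjecture \cite{Yu}. The Assouad--Nagata dimension is a more demanding invariant, for which the size of the covering sets must depend linearly on the scale.

Both dimensions are at most one for a tree, and the reason is simple. The distance from a base point maps the tree to a line, and the preimage of an interval of length $r$ falls into well separated pieces of size comparable to $r$. In this article we find a map to the plane that does the same job for a large class of $\CAT(0)$ $2$--complexes.

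We call a piecewise Euclidean $2$--complex \emph{rational} if it has finitely many isometry types of cells and each corner angle of each $2$--cell is a rational multiple of $\pi$. We assume neither local finiteness nor the existence of a group action.

\begin{thm}\label{thm:Main}
Every rational $\CAT(0)$ $2$--complex has Assouad--Nagata dimension at most two. In particular, its asymptotic dimension is at most two.
\end{thm}

The Euclidean plane shows that the bound cannot be improved. Rational $\CAT(0)$ $2$--complexes include $\CAT(0)$ square complexes, two-dimensional systolic complexes, two-dimensional Euclidean buildings, and the Deligne complexes of two-dimensional Artin groups.

The proof is built on a method from Hruska's study of isolated flats \cite[Sections 4, 7 and 8]{Hruska}. A reduced disc diagram over a $\CAT(0)$ $2$--complex is nonpositively curved, and the Gauss--Bonnet Theorem limits the curvature available to a diagram filling a geodesic triangle. With finitely many shapes of cells, curvature occurs in definite amounts, so a small supply of curvature forces flatness. Hruska applies this reasoning to large triangles. We apply it to triangles with one extremely short side, and obtain an exact first variation formula.

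\subsection{The vector distance}

Suppose all corner angles of $X$ are multiples of $\pi/m$. A segment in a cell of $X$ then has a well defined \emph{slope} between $0$ and $\pi/2m$, which is its angle with the sides of the cell, taken up to sign and modulo $\pi/m$. Its length and slope determine a vector in the Euclidean plane $\E^2$. Fix a base vertex $o$, and let $V(x)$ be the sum of these vectors over the segments that make up the geodesic $[o,x]$. We call $V(x)$ the \emph{vector distance} from $o$ to $x$.

An \emph{$r$--chain} in a metric space is a finite sequence of points in which consecutive terms are at distance at most $r$. Theorem~\ref{thm:Main} is deduced from the following statement.

\begin{thm}\label{thm:Light}
The map $V\colon X\to\E^2$ is $1$--Lipschitz. If $U\subset\E^2$ has diameter at most $r$, then every $r$--chain in $V^{-1}(U)$ has diameter at most $36mr$.
\end{thm}

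In the terminology of Cheeger--Kleiner \cite{CheegerKleiner}, the map $V$ is \emph{Lipschitz light}.

Rationality is needed even to define $V$. We do not know whether Theorem~\ref{thm:Main} holds for complexes with finitely many shapes and irrational angles. Some restriction on the shapes is necessary: using a construction of Kondo \cite{Kondo}, Fukaya and Matsuka have produced proper $\CAT(0)$ $2$--complexes of infinite asymptotic dimension (see the introduction of \cite{BCGO}).

\subsection{Historical background}

Wright showed that the asymptotic dimension of a $\CAT(0)$ cube complex is at most its dimension \cite{Wright}. Lang and Schlichenmaier computed the Assouad--Nagata dimension of Euclidean buildings \cite{LS}. Dymara and Schick treated the asymptotic dimension of general buildings by pulling back covers under the retraction onto an apartment \cite{DymaraSchick}. Our map $V$ is a substitute for that retraction. For a Euclidean building it is, up to a further folding, the familiar Weyl chamber valued distance studied for instance in \cite{KLM}. In a general complex there are no apartments, and a geodesic may change its slope many times.

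For two-dimensional systolic complexes, that is, $\CAT(0)$ simplicial complexes of equilateral triangles, Hoda and Osajda established Property A \cite{HodaOsajda}. Finiteness of the asymptotic dimension was proved only recently, by Blufstein, Chepoi, Gui and Osajda \cite{BCGO}. They bound the Assouad--Nagata dimension of these complexes by $338$, and that of a wider class of systolic complexes by $676$. As part of \cite[Question~5.4]{BCGO}, they ask whether the correct bound for two-dimensional systolic complexes is two. Theorem~\ref{thm:Main} shows that it is. They also ask whether groups acting geometrically on $\CAT(0)$ $2$--complexes have finite Assouad--Nagata dimension \cite[Question~5.1]{BCGO}. Theorem~\ref{thm:Main} answers this question, with the optimal bound, when the angles are rational.

Among two-dimensional Artin groups, finite asymptotic dimension was known in special cases. Tselekidis treats triangle-free defining graphs, and large type groups whose defining graph has no clique on four vertices \cite{Tselekidis}. Groups of extra-large type are hierarchically hyperbolic by Hagen--Martin--Sisto \cite{HMS}, and so have finite asymptotic dimension by \cite{BHS}. To our knowledge the general two-dimensional case was open.

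\subsection{Applications of Theorem~\ref{thm:Main}}

Since local finiteness is not required, Theorem~\ref{thm:Main} applies to actions with infinite stabilizers.

\begin{thm}[Combination theorem]\label{thm:Combination}
Let a finitely generated group $G$ act by cellular isometries on a rational $\CAT(0)$ $2$--complex, with finitely many orbits of cells. If every vertex stabilizer has asymptotic dimension at most $n$, then $\asdim G\le n+2$.
\end{thm}

The passage from a complex to a group acting on it follows the approach of Bell and Dranishnikov \cite{BD01,Bell,BD06}. The new ingredient is the dimension of the complex.

An Artin group with exponents $m_{st}\in\{2,3,\dots,\infty\}$ is \emph{two-dimensional} if
\[
 1/m_{st}+1/m_{tu}+1/m_{su}\le 1
\]
for all triples of distinct standard generators.

\begin{thm}[Artin groups]\label{thm:Artin}
Every finitely generated two-dimensional Artin group has asymptotic dimension at most four.
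\end{thm}

We do not expect four to be the sharp bound. For proper actions we obtain the exact value.

\begin{cor}[Geometric actions]\label{cor:Geometric}
Suppose $G$ acts properly and cocompactly by isometries on a rational $\CAT(0)$ $2$--complex. Then either $G$ is virtually free, or its asymptotic dimension and its Assouad--Nagata dimension are both equal to two.
\end{cor}

\subsection{Summary of the sections}

Sections \ref{sec:Complexes} and \ref{sec:Diagrams} contain background on $2$--complexes and diagrams. In Section~\ref{sec:Vector} we define the vector distance. In Section~\ref{sec:Variation} we use the Gauss--Bonnet Theorem to compute its first variation. Section~\ref{sec:Dimension} contains the proofs of Theorems \ref{thm:Main} and \ref{thm:Light}. The point is that from anywhere in a reduced diagram one can reach the boundary while moving $V$ in either of two fixed directions. In Section~\ref{sec:Groups} we prove the results about groups.

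\section{Piecewise Euclidean $2$--complexes}\label{sec:Complexes}

We refer to Bridson--Haefliger \cite[Chapters I.7, II.3 and II.5]{BH} for the facts in this section.

Let $X$ be a $\CAT(0)$ $2$--complex whose $2$--cells are convex Euclidean polygons, with finitely many isometry types of cells. A \emph{segment} is a straight path in a single cell, and a \emph{polygonal path} is a finite concatenation of segments. Every geodesic $[x,y]$ is polygonal. In fact, for each $R$ there is an $N$ such that every geodesic of length at most $R$ lies in a union of at most $N$ cells.

The \emph{link} $\Lk(x)$ of a point $x\in X$ is the metric graph of directions at $x$. It is a circle of length $2\pi$ if $x$ is interior to a $2$--cell. In general it branches only at directions of edges of $X$. We give it the path metric, with infinite distance between components. The angle between two directions is the minimum of $\pi$ and their distance in the link.

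Every immersed loop in $\Lk(x)$ has length at least $2\pi$. Consequently an immersed path of length at most $\pi$ is a geodesic, and an open ball of radius $\pi$ in $\Lk(x)$ is a tree.

If $s\mapsto x_s$ is a unit speed geodesic and $o\ne x_0$, then $s\mapsto d(o,x_s)$ is convex. Its right derivative at $0$ is $-\cos\beta$, where $\beta$ is the angle at $x_0$ between the geodesic and $[x_0,o]$.

\section{Diagrams and curvature}\label{sec:Diagrams}

A \emph{disc diagram} is a finite contractible planar $2$--complex $D$ with a combinatorial map $\phi$ to a subdivision of $X$. It is \emph{reduced} if no two $2$--cells are folded onto one another across a common edge. We pull back the Euclidean metrics on the cells. The following standard facts can be found in \cite[Section~4]{Hruska}.

\begin{thm}\label{thm:Diagram}
Every closed polygonal path in $X$ is the boundary path of a reduced disc diagram $\phi\colon D\to X$. For each $y\in D$, the induced map from the link of $y$ in $D$ to $\Lk(\phi(y))$ is a length preserving immersion.
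\end{thm}

We write $\partial D$ for the image in $D$ of the boundary path, and call the remaining points \emph{interior}. The link of an interior point is a circle. If the given path is a simple closed curve, then $D$ is homeomorphic to a disc.

Suppose that the path is a geodesic triangle which is a simple closed curve. The \emph{angle} of $D$ at a point is the length of its link. The \emph{excess} at an interior point is its angle minus $2\pi$. The excess at a boundary point other than the three corners is its angle minus $\pi$. By Theorem~\ref{thm:Diagram} every excess is nonnegative, and the angle of $D$ at a corner is at least the corresponding angle in $X$.

\begin{thm}[Gauss--Bonnet for a triangle]\label{thm:GB}
The three corner angles of $D$ and all the excesses add up to $\pi$.
\end{thm}

\section{The vector distance}\label{sec:Vector}

\begin{conv}
From now on $X$ is a rational $\CAT(0)$ $2$--complex with a base vertex $o$. We fix an integer $m\ge2$ such that all corner angles are multiples of $\pi/m$, and we set
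\[
 \theta=\frac{\pi}{2m},\qquad e_0=(1,0),\qquad e_1=(\cos\theta,\sin\theta).
\]
\end{conv}

For a vector $y\in\E^2$ with argument $t$, define
\[
 \tau(y)=\dist\bigl(t,\tfrac{\pi}{m}\Z\bigr)\in[0,\theta],
 \qquad
 \fold(y)=|y|\,\bigl(\cos\tau(y),\sin\tau(y)\bigr).
\]
The rays whose arguments are multiples of $\theta$ divide the plane into $4m$ closed sectors, called \emph{chambers}. On each chamber, $\fold$ agrees with a linear isometry.

A \emph{chart} of a $2$--cell is an isometric embedding in $\E^2$ under which some side, and hence every side, is parallel to a vector with $\tau=0$. Two charts of a cell differ by an isometry whose linear part preserves $\tau$.

\begin{defn}[Slope]
The \emph{slope} $\tau(\xi)$ of a direction $\xi$ in a $2$--cell is the value of $\tau$ on that direction in any chart. A direction along an edge has slope $0$. We write
\[
 \fold(\xi)=\bigl(\cos\tau(\xi),\sin\tau(\xi)\bigr).
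\]
\end{defn}

\begin{defn}[Vector distance]
The \emph{vector length} of a segment with length $s$ and direction $\xi$ is $s\fold(\xi)$. The vector length of a polygonal path is the sum of the vector lengths of its segments. We let $V(x)$ be the vector length of $[o,x]$.
\end{defn}

The directions of slope $0$ or $\theta$ divide each link, apart from its isolated points, into closed arcs of length $\theta$. We call these arcs \emph{chambers} as well. The link does not branch in the interior of a chamber, and $\fold$ sends the two endpoints of a chamber to $e_0$ and $e_1$.

\begin{lem}\label{lem:Wave}
Let $\eta$ be an immersed path in a link, parametrized by arclength. Then there is a constant $t_0$ such that
\[
 \tau\bigl(\eta(t)\bigr)=\dist\bigl(t+t_0,\tfrac{\pi}{m}\Z\bigr)
 \qquad\text{for all }t.
\]
In particular:
\begin{enumerate}
\item the length of an immersed loop is a multiple of $\pi/m$;
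\item if the endpoints of $\eta$ have slopes $a$ and $b$, then the length of $\eta$ is congruent modulo $\pi/m$ to one of the numbers $\pm a\pm b$.
\end{enumerate}
\end{lem}

\begin{proof}
An immersed path cannot turn back inside a chamber. Its slope therefore moves at unit speed from $0$ to $\theta$ and back again, as the formula states. Assertion (2) follows at once. For (1), traverse the loop repeatedly, and note that the right hand side has least period $\pi/m$.
\end{proof}

\section{Narrow triangles are flat}\label{sec:Variation}

When a point $x$ moves, the whole of the geodesic $[o,x]$ may move with it, and may acquire new bends. The next proposition says that the effect on $V$ is nevertheless the same as in the plane.

\begin{defn}[Outward chambers]
Let $x\ne o$, and let $\omega\in\Lk(x)$ be the direction of $[x,o]$. A chamber of $\Lk(x)$ is \emph{outward} if it contains a point at distance at least $\pi$ from $\omega$. Every chamber of $\Lk(o)$ is considered outward.
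\end{defn}

\begin{prop}[First variation]\label{prop:Variation}
Let $s\mapsto x_s$ be a unit speed segment leaving $x=x_0$ in the direction $\xi$. For all sufficiently small $s>0$ we have
\[
 |V(x_s)-V(x)|=s .
\]
If $\xi$ lies in an outward chamber, then for all sufficiently small $s>0$ we have
\[
 V(x_s)-V(x)=s\fold(\xi).
\]
\end{prop}

\begin{proof}
Both statements are clear if $x=o$. Otherwise let $\omega$ be the direction of $[x,o]$, and let $\beta$ be the angle between $\omega$ and $\xi$. If $\beta=\pi$, then $[o,x_s]$ is the concatenation of $[o,x]$ and $[x,x_s]$, and again both statements are clear. If $\beta=0$, then $x_s$ lies on the last segment of $[o,x]$ for small $s$. The first statement follows, and the second is vacuous. So assume that $0<\beta<\pi$.

\medskip
\textbf{Step 1: a triangle with little curvature.}
Let $\beta_s$ be the angle at $x_s$ between $[x_s,o]$ and $[x_s,x]$. The convex function $s\mapsto d(o,x_s)$ has right derivative $-\cos\beta$ at $0$ and left derivative $\cos\beta_s$ at $s>0$. By convexity the second quantity tends to the first as $s\to0$. Hence
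\[
 \delta_s=\pi-\beta-\beta_s\longrightarrow0 .
\]
In particular, $\beta_s>0$ for small $s$.

Let $v=v(s)$ be the last common point of $[o,x]$ and $[o,x_s]$. Since $0<\beta<\pi$, the point $v$ is different from $x$ and $x_s$. Two geodesics in $X$ have connected intersection, and $\beta$ and $\beta_s$ are positive, so the triangle with corners $v,x,x_s$ is a simple closed curve. Fill it with a reduced disc diagram $D$, and use the same names for the corners of $D$. Let $\alpha_v$ and $\alpha_x$ be the angles of $D$ at $v$ and $x$. The angle at $x_s$ is at least $\beta_s$, so Theorem~\ref{thm:GB} gives
\begin{equation}\label{eq:GB}
 \alpha_v+(\alpha_x-\beta)+(\text{sum of all excesses})\le\delta_s .
\end{equation}
Each term on the left is nonnegative.

\medskip
\textbf{Step 2: most of the terms vanish.}
By Lemma~\ref{lem:Wave}(1), the excess at an interior point is a multiple of $\pi/m$.

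Only finitely many slopes occur along $[o,x]$ and $[x,x_s]$, and they do not depend on $s$. Consider a point of these two sides of $D$ other than $v$ and $x_s$. Its link maps to an immersed path whose endpoints have slopes in this finite set. By Lemma~\ref{lem:Wave}(2), its angle belongs to a closed discrete subset of the real line that does not depend on $s$.

Thus there is a constant $c>0$, independent of $s$, such that each of the following is either zero or at least $c$: the excess at an interior point, the excess at a point of $[v,x]$ or $[x,x_s]$, and the number $\alpha_x-\beta$. Once $\delta_s<c$, they all vanish by \eqref{eq:GB}.

\medskip
\textbf{Step 3: developing the diagram.}
The disc $D$ is now flat, so it admits a developing map $\dev\colon D\to\E^2$. Choose this map to agree with a chart on one $2$--cell of $D$. It then agrees with a chart on every $2$--cell. Indeed, crossing an edge of the subdivision that is interior to a cell of $X$ does not change the chart, because $D$ is reduced. On crossing an edge of $X$, the next cell has a side parallel to a vector with $\tau=0$. It follows that the vector length of each segment of $\partial D$ is obtained by applying $\fold$ to its developed vector.

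The side $[v,x]$ develops to a straight segment. Let $a$ be its unit direction, and assume after a reflection in the horizontal axis that $D$ lies to its left. The side $[v,x_s]$ starts at an angle $\alpha_v$ to the left of $a$, and at each bend it turns further left by the excess there. By \eqref{eq:GB}, all of its directions lie to the left of $a$, within an angle $\delta_s$.

Let $C$ be the chamber of $\E^2$ containing $a$ and the directions immediately to its left. Since $\tau(a)=\tau(\omega)$, the angle from $a$ to the left wall of $C$ has a positive lower bound independent of $s$. So for small $s$, all the directions of both $[v,x]$ and $[v,x_s]$ lie in $C$. Let $A$ be the linear isometry that agrees with $\fold$ on $C$. Adding up vector lengths, we obtain
\begin{align*}
 V(x)-V(v)&=A\bigl(\dev(x)-\dev(v)\bigr),\\
 V(x_s)-V(v)&=A\bigl(\dev(x_s)-\dev(v)\bigr).
\end{align*}
Therefore
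\begin{equation}\label{eq:Difference}
 V(x_s)-V(x)=A\bigl(\dev(x_s)-\dev(x)\bigr).
\end{equation}
The side $[x,x_s]$ develops to a straight segment of length $s$. This proves the first statement.

\medskip
\textbf{Step 4: outward directions.}
Suppose $\xi$ lies in an outward chamber. Let $\xi'$ be a point of that chamber nearest to $\xi$ among those at distance at least $\pi$ from $\omega$. The distance from $\omega$ has no local minimum in the interior of the chamber, so it increases at unit speed from $\xi$ to $\xi'$. Thus the geodesic from $\omega$ to $\xi$ in $\Lk(x)$ extends along the chamber to an immersed path of length $\pi$ ending at $\xi'$.

Since $\alpha_x=\beta<\pi$, the link of $x$ in $D$ maps onto the geodesic from $\omega$ to $\xi$. It develops to the arc of the unit circle from $-a$ to the direction $b$ of $\dev(x_s)-\dev(x)$, and this development preserves slopes. Continue it isometrically along the circle as far as $\xi'$, which is sent to $a$. By the formula in Lemma~\ref{lem:Wave}, the continuation also preserves slopes. Hence no direction strictly between $b$ and $a$ has slope $0$ or $\theta$. As $b$ lies to the left of $a$, we conclude that $b\in C$. Equation \eqref{eq:Difference} now reads
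\[
 V(x_s)-V(x)=s\fold(b)=s\fold(\xi). \qedhere
\]
\end{proof}

\begin{cor}\label{cor:Lipschitz}
The map $V\colon X\to\E^2$ is $1$--Lipschitz.
\end{cor}

\begin{proof}
Let $\gamma\colon[0,l]\to X$ be a geodesic. Apply Proposition~\ref{prop:Variation} in both directions at each point of $\gamma$. This shows that $V\circ\gamma$ is continuous, and that the largest $t$ with $|V(\gamma(t))-V(\gamma(0))|\le t$ cannot be less than $l$.
\end{proof}

\section{Rational $2$--complexes have dimension at most two}\label{sec:Dimension}

A point of $X$ need not have any outward chamber. At an interior point of a reduced diagram, however, the diagram itself supplies one.

\begin{lem}[Reaching the boundary]\label{lem:Escape}
Let $\phi\colon D\to X$ be a reduced disc diagram, let $z\in D$, and let $e\in\{e_0,e_1\}$. Then there are $z'\in\partial D$ and $s\ge0$ such that
\[
 d\bigl(\phi(z),\phi(z')\bigr)\le s
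 \qquad\text{and}\qquad
 V\bigl(\phi(z')\bigr)=V\bigl(\phi(z)\bigr)+se .
\]
\end{lem}

\begin{proof}
Consider all pairs $(z',s)\in D\times[0,\infty)$ satisfying the two displayed conditions. This set contains $(z,0)$, and it is compact because $V\circ\phi$ is continuous. Choose a pair with $s$ maximal, and suppose that $z'$ is an interior point.

The link of $z'$ maps to an immersed loop in $\Lk(\phi(z'))$. Such a loop is a union of chambers, and it cannot be contained in an open ball of radius $\pi$, since that ball is a tree. So the loop traverses an outward chamber. Let $\xi$ be the endpoint of this chamber with $\fold(\xi)=e$, and move from $z'$ a short distance $t$ in a direction of $D$ that maps to $\xi$. By Proposition~\ref{prop:Variation}, the new point satisfies the two conditions with $s+t$ in place of $s$. This contradicts maximality.
\end{proof}

Two long rays in the plane with a common origin and directions $e_0$ and $e_1$ cannot end in the same small ball. This observation gives the main estimate.

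\begin{prop}\label{prop:Paths}
Let $c$ be a polygonal path in $X$ from $p$ to $q$. If $V(c)$ lies in a closed ball of radius $r>0$, then $d(p,q)\le24mr$.
\end{prop}

\begin{proof}
Let $u\colon X\to[0,\infty)$ be the first coordinate of $V$, and let $h$ be the first coordinate of the center of the ball. Then $|u-h|\le r$ on $c$. Along any geodesic leaving $o$, the function $u$ increases at a rate of at least $\cos\theta$. Set
\[
 L=r+\frac{3r}{\sin\theta},\qquad \ell=\frac{L+r}{\cos\theta}.
\]
Since $\sin\theta\ge1/m$ and $\cos\theta\ge1/\sqrt2$, we have $\ell\le\sqrt2\,(2+3m)r\le6mr$. It suffices to show that $d(p,q)\le4\ell$.

If $h\le L$, then $p$ and $q$ are within $\ell$ of $o$, and we are done. Assume that $h>L$, and let $\phi\colon D\to X$ be a reduced disc diagram for the closed path formed by $[o,p]$, $c$ and $[q,o]$. Note that $u\circ\phi\le h+r$ on $\partial D$. Note also that
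\begin{itemize}
\item[($*$)] a point of $[o,p]$ at which $u\ge h-L$ is within $\ell$ of $p$, and likewise for $q$.
\end{itemize}
Let $Z\subset D$ be the level set on which $u\circ\phi=h-L$.

We claim that $\phi(z)$ is within $2\ell$ of $p$ or $q$ for every $z\in Z$. For $i=0,1$, apply Lemma~\ref{lem:Escape} with $e=e_i$ to obtain $z_i\in\partial D$ and $s_i\ge0$. Comparing first coordinates gives
\[
 h-L+s_i\cos\theta\le u\bigl(\phi(z_i)\bigr)\le h+r,
\]
so $s_i\le\ell$. Suppose that $\phi(z_0)$ and $\phi(z_1)$ both lie on $c$. Then $h-L+s_0\ge h-r$, and hence
\[
 2r\ge\bigl|V(\phi(z_0))-V(\phi(z_1))\bigr|
   =|s_0e_0-s_1e_1|\ge s_0\sin\theta\ge(L-r)\sin\theta=3r .
\]
This is impossible. So one of the points $\phi(z_i)$ lies on $[o,p]\cup[o,q]$. It is within $\ell$ of $\phi(z)$, and by ($*$) it is within $\ell$ of $p$ or $q$. The claim follows.

As $D$ is contractible, its boundary path extends to a continuous map from a solid triangle, with sides corresponding to $[o,p]$, $c$ and $[q,o]$. The pullback of $u$ is less than $h-L$ at the corner $o$ and greater than $h-L$ on the opposite side. A closed set that separates a corner of a triangle from the opposite side contains a connected set meeting the other two sides. Therefore $\phi(Z)$ contains a connected set meeting both $[o,p]$ and $[o,q]$.

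By the claim, this connected set is covered by the closed balls of radius $2\ell$ about $p$ and $q$. By ($*$) it meets both. So the two balls intersect, and $d(p,q)\le4\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Light}]
The first assertion is Corollary~\ref{cor:Lipschitz}. Given an $r$--chain in $V^{-1}(U)$, join consecutive points by geodesics. Every point of the resulting path is within $r/2$ of the chain, so its image under $V$ is within $3r/2$ of a fixed point of $U$. Apply Proposition~\ref{prop:Paths} to the subpath between any two points of the chain.
\end{proof}

\begin{defn}[Dimension]
A family of subsets of a metric space is \emph{$s$--disjoint} if distinct members are at distance at least $s$. A space $Y$ has $\asdim Y\le n$ if for every $s>0$ it is covered by $n+1$ families, each $s$--disjoint, whose members have uniformly bounded diameter. It has \emph{Assouad--Nagata dimension} $\ANdim Y\le n$ if the bound on diameters can be taken to be $Cs$, with $C$ independent of $s$.
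\end{defn}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Rescaling a three-colored hexagonal tiling, we find $C\ge1$ such that for every $s>0$ the plane is covered by three $s$--disjoint families $\mathcal U_0,\mathcal U_1,\mathcal U_2$ of sets of diameter at most $Cs$. For $U\in\mathcal U_i$, call two points of $V^{-1}(U)$ equivalent if they are joined by an $s$--chain in $V^{-1}(U)$. Let $\mathcal V_i$ be the family of all equivalence classes, as $U$ ranges over $\mathcal U_i$.

The three families $\mathcal V_i$ cover $X$. Each is $s$--disjoint, because $V$ is $1$--Lipschitz. By Theorem~\ref{thm:Light} with $r=Cs$, their members have diameter at most $36mCs$.
\end{proof}

\section{Groups acting on rational $2$--complexes}\label{sec:Groups}

\begin{proof}[Proof of Corollary~\ref{cor:Geometric}]
The group $G$ is finitely presented and quasi-isometric to the complex. Since a word metric is uniformly discrete, Theorem~\ref{thm:Main} gives $\asdim G\le\ANdim G\le2$. A finitely presented group of asymptotic dimension at most one is virtually free \cite{FujiwaraWhyte,Gentimis}.
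\end{proof}

For actions that are not proper we use two theorems of Bell and Dranishnikov. Subsets of a finitely generated group carry the restriction of a left invariant word metric.

\begin{thm}[Union theorems, \cite{BD01}]\label{thm:Union}
A finite union of subspaces of asymptotic dimension at most $n$ has asymptotic dimension at most $n$. The same conclusion holds for an arbitrary union $\bigcup_i Y_i$, provided that $\asdim Y_i\le n$ uniformly in $i$, and that for every $r$ there is a subspace $Z_r$ with $\asdim Z_r\le n$ such that the sets $Y_i\setminus Z_r$ are $r$--disjoint.
\end{thm}

\begin{thm}[{\cite[Theorem~2]{BD06}}]\label{thm:Hurewicz}
Let a finitely generated group $G$ act by isometries on a metric space $Y$ with $\asdim Y\le k$, and let $y\in Y$. Suppose that for every $R$ the set $\{g\in G: d(y,gy)\le R\}$ has asymptotic dimension at most $n$. Then $\asdim G\le n+k$.
\end{thm}

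We verify the hypothesis of Theorem~\ref{thm:Hurewicz} by induction on the distance from $o$. For a closed cell $\sigma$ of $X$, let $p_\sigma$ be the unique point of $\sigma$ nearest to $o$, and let $f(\sigma)=d(o,p_\sigma)$.

\begin{lem}\label{lem:Finite}
Fix $R\ge0$. Among the cells with $f(\sigma)\le R$, there are only finitely many values of $f(\sigma)$, and only finitely many isometry types of pairs $(\sigma,p_\sigma)$.
\end{lem}

\begin{proof}
The set $[o,p_\sigma]\cup\sigma$ lies in a connected subcomplex $Y$ whose number of cells is bounded in terms of $R$. There are finitely many possibilities for the triple $(Y,o,\sigma)$, up to isomorphisms that are isometric on cells. The path metric of $Y$ is at least the metric of $X$, and the two agree on the pair $o,p_\sigma$. So the triple determines both $f(\sigma)$ and $p_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Combination}]
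Choose a finite set $\Sigma$ of cells that is closed under taking faces, contains $o$, and meets every orbit. For each cell $\sigma$ and each $t\ge0$, put
\[
 K_\sigma=\{g\in G: g^{-1}\sigma\in\Sigma\},
 \qquad
 W_t=\bigcup_{f(\sigma)\le t}K_\sigma .
\]
Each $K_\sigma$ is a nonempty finite union of left cosets of cell stabilizers. A cell stabilizer has a finite index subgroup fixing a vertex, so $\asdim K_\sigma\le n$. This bound is uniform, since $K_{g\sigma}=gK_\sigma$ and there are finitely many orbits.

The set $\{g:d(o,go)\le R\}$ is contained in $W_R$. By Theorems \ref{thm:Main} and \ref{thm:Hurewicz}, it is enough to show that $\asdim W_t\le n$ for all $t$.

Call $\sigma$ \emph{critical} if $p_\sigma$ lies in no proper face of $\sigma$. Any cell $\sigma$ has a critical face $\sigma'$, possibly $\sigma$ itself, with $f(\sigma')=f(\sigma)$, and then $K_\sigma\subset K_{\sigma'}$. So only critical cells are needed in the definition of $W_t$. In particular $W_0=K_o$. By Lemma~\ref{lem:Finite} we may argue by induction over the values of $f$. Let $t'<t$ be consecutive values, and assume that $\asdim W_{t'}\le n$.

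Fix $r>0$. Let $\sigma_1\ne\sigma_2$ be critical cells with $f(\sigma_1)=f(\sigma_2)=t$, and suppose that $g_1\in K_{\sigma_1}$ and $g_2\in K_{\sigma_2}$ are at distance at most $r$. The points $p_{\sigma_1}$ and $p_{\sigma_2}$ are distinct, and both are at distance $t$ from $o$. By the $\CAT(0)$ inequality their midpoint is strictly closer to $o$. So the smallest cell $\nu$ containing that midpoint has $f(\nu)\le t'$.

We have $g_1^{-1}\sigma_1\in\Sigma$ and $g_1^{-1}\sigma_2\in g_1^{-1}g_2\Sigma$. These two cells therefore belong to a finite set depending only on $r$. Each cell has a finite isometry group, so by Lemma~\ref{lem:Finite} the points $g_1^{-1}p_{\sigma_1}$ and $g_1^{-1}p_{\sigma_2}$ belong to a finite set depending only on $r$ and $t$. The same is then true of their midpoint, and of the cell $g_1^{-1}\nu$. Hence there is a constant $\rho=\rho(r,t)$ such that $K_{g_1^{-1}\nu}$ contains an element of length at most $\rho$. It follows that $g_1$ is within $\rho$ of $K_\nu\subset W_{t'}$.

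Let $Z_r$ be the $\rho$--neighborhood of $W_{t'}$. Then $\asdim Z_r\le n$, and we have shown that the sets $K_\sigma\setminus Z_r$, for $\sigma$ critical with $f(\sigma)=t$, are $r$--disjoint. Theorem~\ref{thm:Union} now gives $\asdim W_t\le n$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Artin}]
A two-dimensional Artin group acts by cellular isometries, with finitely many orbits of cells, on its modified Deligne complex. Charney and Davis proved that this complex is $\CAT(0)$ in the Moussong metric \cite{CharneyDavis}. It has finitely many shapes of cells, and its $2$--cells are Euclidean triangles with angles
\[
 \frac{\pi}{2m_{st}},\qquad \frac{\pi}{2},\qquad \frac{\pi}{2}-\frac{\pi}{2m_{st}},
\]
where $m_{st}<\infty$. So the complex is rational.

Each vertex stabilizer is trivial, infinite cyclic, or an Artin group on two generators with finite exponent. A group of the last kind is virtually the product of $\Z$ with a free group, and has asymptotic dimension at most two. Now apply Theorem~\ref{thm:Combination} with $n=2$.
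\end{proof}

\end{document}
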